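\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{main}{Main Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\C{\mathbf C}\def\F{\mathbf F}\def\P{\mathbf P}
\def\OO{\mathcal O}\def\Qp{\overline{\Q}_p}\def\g{\mathfrak g}\def\d{\mathfrak d}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\PGL{\mathrm{PGL}}\def\PSL{\mathrm{PSL}}
\def\ad{\mathrm{ad}^0}\def\Fr{\mathrm{Frob}}\def\tr{\operatorname{tr}}
\def\rb{\overline\rho}\def\Rt{\widetilde R}

\begin{document}
\title{Galois Representations of Partial Weight One Are Rigid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the adjoint Bloch--Kato Selmer group vanishes for odd two-dimensional Galois representations of totally real fields whose Hodge--Tate weights coincide at some places above $p$, provided that $p$ splits completely and some standard hypotheses hold. The proof constructs a Hilbert modular form of partial weight one with coefficients in the universal deformation ring.
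\end{abstract}
\maketitle

\section{Introduction}

The conjectures of Bloch and Kato \cite{BK} predict that an irreducible geometric representation $\rho$ of the Galois group of a number field $F$ is rigid, in the sense that
\[H^1_f(F,\ad\rho)=0.\]
Suppose that $F$ is totally real and that $\rho$ is two-dimensional and totally odd. When the Hodge--Tate weights are distinct at every place above $p$, the prediction is known in great generality \cite{Al,NT,KP}; see \cite{AHTW} for regular weights in higher rank. When $\rho$ has finite image, it follows from the finiteness of class groups. Between these lies partial weight one, where the weights are distinct at some places and equal at the others. To our knowledge no non-dihedral case has been proved there. This note treats partial weight one at totally split primes, with any number of irregular places.

The nearest results in irregular weight concern $F=\Q$. Calegari and Geraghty \cite{CG} and Calegari \cite{Ca} identified unramified deformation rings with Hecke algebras of weight one, and Calegari, Geraghty and Harris \cite{CGH} proved rigidity for many modular abelian surfaces. The general method of \cite{CG} needs local--global compatibility for torsion classes in higher coherent cohomology. We use only global sections.

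\subsection{The Method}
Hecke operators act semisimply on complex modular forms. It is therefore enough to show that every first-order geometric deformation of $\rho$ is modular. We prove more: the whole deformation ring, torsion and nilpotents included, is the coefficient ring of a modular form (Theorem \ref{thm:univ}).

We first let the weight vary at the irregular places. The resulting ring is free over weight space and is approximated by forms of regular weight. This step follows the strategy of \cite{Ca} and uses the finiteness method of Khare and Wintenberger \cite{KW}. Specializing to weight one gives forms on an ordinary locus, one for each choice of Frobenius eigenvalues. We combine them as Buzzard and Taylor \cite{BT} combine companion forms; for parallel weight one over totally real fields, see \cite{Ka,PS}.

It remains to remove the poles along the supersingular divisors. In weight one, the Hecke operator at a place above $p$ turns a pole of order $\mu$ modulo $p$ into one of order $p\mu+1$. So a finite module which is stable under this operator has no poles. The principle that Hecke stability forces holomorphy is due to Schaeffer \cite{Sc}, who used operators away from the characteristic. Our version is also related to the doubling argument of \cite{CG}.

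Representations are taken projectively, so that weights of mixed parity such as $[2,1]$ are allowed.

\begin{main}
Let $F\ne\Q$ be totally real, and let $p\ge7$ split completely in $F$. Let $r:G_F\to\PGL_2(\Qp)$ be continuous and unramified almost everywhere. Assume the following.
\begin{enumerate}
\item No complex conjugation lies in the kernel of $r$.
\item $\ad r$ is irreducible, and $\overline r(G_{F(\zeta_p)})$ fixes no point of $\P^1(\overline\F_p)$.
\item At each $v\mid p$, $\ad r$ is crystalline with Hodge--Tate weights $\{1-k_v,0,k_v-1\}$, where $1\le k_v\le p-1$. The $k_v$ which exceed $1$ all have the same parity.
\end{enumerate}
Then $H^1_f(F,\ad r)=0$.
\end{main}

\begin{cor}\label{cor:geom}
Let $X$ be a variety over a totally real field $F$ which is either an abelian fourfold of Mumford type, or a K3 surface whose transcendental Hodge structure has dimension three over a totally real endomorphism field. Let $\g$ be the Lie algebra of its Hodge group. There is a finite totally real extension $F_1/F$ such that $H^1_f(F,\g\otimes\Q_p)=0$ for all but finitely many primes $p$ which split completely in $F_1$.
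\end{cor}

Explicit varieties over $\Q$ of both kinds are given in \cite{BHPS,EJ}. Theorem \ref{thm:univ} also produces new forms. A non-CM form of partial weight one was first found, by computation, in \cite{MS}.

\begin{cor}\label{cor:inf}
Over $\Q(\sqrt2)$ there are infinitely many non-CM cuspidal Hilbert eigenforms of weight $[2,1]$, no two of which are twists of each other.
\end{cor}

\begin{remark}
We do not treat primes which fail to split completely, or reducible residual representations. For the representation attached to an arbitrary form of partial weight one, the crystallinity in (3) is predicted by local--global compatibility at good primes. It is a hypothesis here, which we verify in the two corollaries.
\end{remark}

\section{Hilbert Modular Forms}

Let $F$ and $p$ be as in the Main Theorem. Put $d=[F:\Q]$, and let $\d$ be the different. We fix an isomorphism $\Qp\cong\C$, which matches the places $v\mid p$ with the real embeddings of $F$. Let $E/\Q_p$ be a sufficiently large finite extension, with integers $\OO$, uniformizer $\varpi$ and residue field $\F$, and put $\OO_\nu=\OO/\varpi^\nu$. Frobenius elements are geometric and correspond to uniformizers. The cyclotomic character $\varepsilon$ has Hodge--Tate weight $-1$, and $\varepsilon(x)=x|x|_p$ on $\Q_p^\times$.

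Fix a weight $k=(k_v)_{v\mid p}$. Let $\Sigma_1$ be the set of $v$ with $k_v=1$, and $\Sigma_2$ the set of the other places above $p$. Let $S$ be the set of places above a finite set of primes which contains $2$, $p$ and the primes ramified in $F$. Let $N\ge4$ be an integer whose prime factors are those below $S$ other than $p$.

For $j\in\Z^{\Sigma_1}$, consider the lattice of row vectors
\[L_j=\Bigl(\prod_{v\in\Sigma_1}v^{j_v}\Bigr)\oplus\d^{-1}\subset F^2,\]
and let $\Gamma_j\subset\SL(L_j)$ be the principal congruence subgroup of level $N$. For $z\in\mathbf H^d$, the torus $\C^d/\{az+b:(a,b)\in L_j\}$ has real multiplication, a level structure, and a polarization datum given by $\mathrm{Tr}\circ\det$. The moduli scheme $X_j$ of such objects is smooth over $\Z_p[\zeta_N]$, with geometrically irreducible fibres and complex points $\Gamma_j\backslash\mathbf H^d$ \cite{Ra}. We regard it over $\OO$.

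The Hodge bundle is a sum of line bundles $\omega_v$. A \emph{form of weight $k$ with coefficients in $A$} is a section of $\omega^k=\bigotimes\omega_v^{k_v}$ on $X_j\otimes A$. Since $d>1$, the Koecher principle identifies these with sections on a toroidal compactification. The theorem on formal functions then gives
\begin{equation}\label{eq:koecher}
H^0(X_j,\omega^k)=\varprojlim_\nu H^0(X_j\otimes\OO_\nu,\omega^k).
\end{equation}
The partial Hasse invariant $H_v\in H^0(X_j\otimes\F,\omega_v^{p-1})$ has a reduced divisor $D_v$, and these divisors cross normally \cite{GO}. Write $X_{j,\nu}^{\mathrm{ord}}$ for the complement of $\bigcup_{v\in\Sigma_1}D_v$ in $X_j\otimes\OO_\nu$.

\subsection{Fourier Expansions}
Let $X_j(n)\to X_j$ classify closed immersions $i_v:\mu_{p^n}\to A[v^n]$ for $v\in\Sigma_1$. It is \'etale. Modulo $\varpi^\nu$ it is a torsor over $X_{j,\nu}^{\mathrm{ord}}$ under $\prod_{v\in\Sigma_1}(\Z/p^n)^\times$, and its special fibre is geometrically irreducible by Ribet's theorem \cite{DR,Hi}. Over $\C$, $i_v$ corresponds to the vector $(0,p^{-n})$ at $v$.

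For every $j$, the Tate object at infinity is a quotient of the same torus $\mathbf G_m\otimes\d^{-1}$. This supplies differentials and immersions $i_v$, and hence expansions $\sum a(\xi)q^\xi$, where $q^\xi=e^{2\pi i\mathrm{Tr}(\xi z)}$. We use the $q$-expansion principle in two forms. A section on $X_j(n)\otimes\OO_\nu$ is determined by its expansion. A holomorphic form of this level whose expansion lies in $\OO$ is a section on $X_j(n)$.

For $n\ge\nu$ there is a unique generator $\theta_v$ of $\omega_v$ on $X_j(n)\otimes\OO_\nu$ with $i_v^*\theta_v=dt/t$. Its expansion is $1$.

\subsection{Hecke Operators}
The group $\SL_2(\mathbf A_{F,f})$ acts by right translation on holomorphic forms of all congruence levels. An element $h$ replaces the value on a lattice $L$ by the value on $Lh^{-1}$. Once a place $v\in\Sigma_1$ is fixed, we write $j+1$ for the index obtained by adding $1$ to $j_v$. The following operators are defined on the schemes $X_j(n)$.

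\begin{itemize}
\item For $w\notin S$, with uniformizer $\varpi_w$ and norm $q_w$, $T_w$ is the double coset of $\mathrm{diag}(\varpi_w^{-1},\varpi_w)$ for $\SL_2(\OO_{F,w})$. It is given by isogenies of degree prime to $p$, so it commutes with multiplication by $\theta_v$.
\item For $v\in\Sigma_1$ and $u\in\Z_p^\times$, $\langle u\rangle_v$ is $\mathrm{diag}(u^{-1},u)$ at $v$. It replaces $i_v$ by $u^{-1}i_v$, so $\langle u\rangle_v\theta_v=u\theta_v$.
\item For $v\in\Sigma_1$, the map $A\mapsto A/A[v]$ is an isomorphism $X_{j+2}(n)\to X_j(n)$, once the $v$-divisible groups are identified by dividing the isogeny by $p$. Let $s_v$ be pullback along it. It fixes every $\theta_{v'}$. On holomorphic forms of weight $m$ at $v$, it is $p^{-m}$ times the action of $\mathrm{diag}(p^{-1},p)$ at $v$.
\end{itemize}

On holomorphic forms of a fixed weight and level, $T_w$ is diagonalizable. Indeed, it is self-adjoint on cusp forms, and their complement, which is nonzero only in parallel weight, is spanned by Eisenstein eigenforms \cite{Sh}.

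Finally, let $v\in\Sigma_1$, and let $Z$ classify points $A$ of $X_{j+1}$ together with a finite flat subgroup $C\subset A[v]$ of order $p$. Let $\pi:A\to A/C$ be the quotient map. The projections $p_1:Z\to X_{j+1}$ and $p_2:Z\to X_j$, to $A$ and $A/C$, are finite flat of degree $p+1$. This is the same local statement as for modular curves, since $A[v^\infty]$ has height two and dimension one. In weight $k$, put
\[T_vf=p^{-1}\operatorname{Tr}_{p_1}(\pi^*p_2^*f).\]

\begin{lemma}\label{lem:Tv}
The operator $T_v$ comes from a morphism of sheaves $p_{1*}p_2^*\omega^k\to\omega^k$ on $X_{j+1}$. If $f$ is a section on $X_{j,\nu}^{\mathrm{ord}}$ with expansion $\sum a(\xi)q^\xi$, then
\begin{equation}\label{eq:Tv}
(T_vf)(q)=\sum_{v(\xi)>j_v}a(\xi)q^\xi+(s_vf)(q).
\end{equation}
If $f$ is a rational section on $X_j\otimes\F$ whose largest pole order along the components of $D_v$ is $\mu\ge1$, then $T_vf$ has a pole of order $p\mu+1$ along a component of $D_v$.
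\end{lemma}

\begin{proof}
Work over $\Z_p[\zeta_N]$. Over the formal completion of the locus $H_v\ne0$, the scheme $Z$ splits into two parts. On the first, $C$ is multiplicative and $p_1$ is an isomorphism. On the second, $C$ is \'etale and $p_2$ is an isomorphism. Write $T_v=V+U$ accordingly.

On the first part, $\pi^*$ is $p$ times an isomorphism on $\omega_v$, and $k_v=1$, so $V$ is integral. On the second, $p_1p_2^{-1}$ is finite flat of degree $p$ with purely inseparable reduction. Its trace is divisible by $p$, so $U$ is integral. Hence $\operatorname{Tr}_{p_1}\pi^*$ vanishes modulo $p$ generically on the special fibre. That fibre is integral, so it vanishes modulo $p$ everywhere. This proves the first assertion.

On the Tate object of index $j+1$, the \'etale subgroups contribute the average of $p$ translates of $f$, which is the first term of \eqref{eq:Tv}. The quotient by the multiplicative subgroup is the quotient of the Tate object of index $j+2$ by its $v$-torsion. This gives the second term.

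Now work modulo $\varpi$. Let $\varphi:X_{j+1}\otimes\F\to X_j\otimes\F$ be the partial Frobenius at $v$. It is finite and surjective, with $\varphi^*\omega_v=\omega_v^p$, $\varphi^*H_v=H_v^p$, and $\varphi^*\omega_{v'}=\omega_{v'}$ for $v'\ne v$. On $\omega_v$, the map $p^{-1}\pi^*$ is inverse to pullback by Verschiebung, which is $H_v$. Therefore
\[Vf=H_v^{-1}\varphi^*f.\]
So $Vf$ has a pole of order $p\mu+1$ along some component of $D_v$.

Suppose $g$ is regular at the generic points of $D_v$. Then so is $T_vg$, because both projections are finite flat and $p_1^{-1}D_v=p_2^{-1}D_v$ as sets. Thus $Ug=T_vg-Vg$ has at most simple poles along $D_v$.

The reduction $\varphi'$ of $p_1p_2^{-1}$ on the \'etale part is again a partial Frobenius, followed by the isomorphism $X_{j-1}\cong X_{j+1}$. Let $t$ be an equation for $D_v\subset X_{j+1}\otimes\F$ at its generic points. Then $\varphi'^*t$ vanishes along $D_v$, and
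\[t^\mu\,Uf=U\bigl((\varphi'^*t)^\mu f\bigr).\]
Hence $Uf$ has poles of order at most $\mu+1<p\mu+1$, and it cannot cancel the pole of $Vf$.
\end{proof}

\subsection{Hecke Stability}

\begin{prop}\label{prop:stable}
For $j\in\Z^{\Sigma_1}$, let $M_j\subset H^0(X_{j,\nu}^{\mathrm{ord}},\omega^k)$ be a finite $\OO$-submodule. Suppose that $T_vM_j\subset M_{j+1}$ and $s_vM_j=M_{j+2}$ for all $j$ and all $v\in\Sigma_1$. Then every element of $M_j$ extends to $X_j\otimes\OO_\nu$.
\end{prop}

\begin{proof}
Fix $v$ and the coordinates of $j$ other than $j_v$. Let $\mathcal W_j$ be the semilocalization of $\omega^k$ at the generic points of $D_v$, and let $t$ lift an equation for $D_v$. The module of polar parts is
\[P_j^{(\nu)}=(\mathcal W_j/\varpi^\nu)[1/t]\big/(\mathcal W_j/\varpi^\nu).\]
By Lemma \ref{lem:Tv}, $T_v$ maps $P_j^{(\nu)}$ to $P_{j+1}^{(\nu)}$. Since $\varpi,t$ is a regular sequence, multiplication by $\varpi^{\nu-1}$ identifies $P_j^{(1)}$ with the $\varpi$-torsion of $P_j^{(\nu)}$, compatibly with $T_v$ and $s_v$.

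Let $Q_j\subset P_j^{(1)}$ be the $\varpi$-torsion in the image of $M_j$. These are finite sets, $T_vQ_j\subset Q_{j+1}$, and $s_v$ identifies $Q_j$ with $Q_{j+2}$, preserving pole orders. So the pole orders in all the $Q_j$ are bounded. An element of maximal positive order would contradict Lemma \ref{lem:Tv}. Hence every $Q_j$ is zero, and so is the image of $M_j$ in $P_j^{(\nu)}$.

Thus the elements of $M_j$ are regular in codimension one on $X_j\otimes\OO_\nu$. This scheme is Cohen--Macaulay, so they extend.
\end{proof}

\section{A Universal Form}

Assume that $1\le k_v\le p-1$, and fix $m\in\{2,3\}$ with $k_v\equiv m\pmod 2$ for $v\in\Sigma_2$. Let $\delta=\psi\varepsilon^{1-m}$, where $\psi:G_{F,S}\to\OO^\times$ has finite order. Let $\rb:G_{F,S}\to\GL_2(\F)$ have determinant $\overline\delta$. Throughout this section we assume:
\begin{quote}
$\rb$ is totally odd, arises from a cuspidal Hilbert eigenform of regular weight, and is absolutely irreducible on $G_{F(\zeta_p)}$.
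\end{quote}
Let $R_S$ be its universal deformation ring with determinant $\delta$.

For $v\mid p$, fix a character $\eta_v:G_v\to\OO^\times$ such that $\eta_v(p)=1$ and $\delta\eta_v^{-2}\varepsilon^{k_v-1}$ is unramified. If $v\in\Sigma_2$, then $\eta_v$ is $\varepsilon^{(k_v-m)/2}$ times a character of finite order. Let $R$ be the quotient of $R_S$ classifying the deformations $\rho$ for which $\rho|_{G_v}\otimes\eta_v^{-1}$ is
\begin{itemize}
\item unramified, if $v\in\Sigma_1$;
\item Fontaine--Laffaille with weights $\{0,k_v-1\}$, if $v\in\Sigma_2$.
\end{itemize}
We assume that $\rb$ satisfies these conditions. No condition is imposed at the other places of $S$.

\begin{theorem}\label{thm:univ}
The ring $R$ is finite over $\OO$. For $N$ sufficiently divisible, there is a form $f$ of weight $k$ and level $\Gamma_0$ (that is, $j=0$) with coefficients in $R$, whose coefficient at $\xi=1$ is $1$, and which satisfies
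\[T_wf=\bigl(q_w\tr\ad\rho^{\mathrm{univ}}(\Fr_w)-1\bigr)f\qquad(w\notin S).\]
\end{theorem}

\subsection{Regular Weights}
We rely on the following known results.

\begin{theorem}\label{thm:known}
At each $v\mid p$, fix distinct Hodge--Tate weights and an inertial type, compatibly with $\delta$. Let $R'$ be the quotient of $R_S$ cut out by the corresponding reduced, $\OO$-flat, potentially crystalline lifting rings. Then:
\begin{enumerate}
\item[(a)] $R'$ is finite over $\OO$.
\item[(b)] Each $\Qp$-point $\rho$ of $R'$ is attached to a cuspidal Hilbert eigenform, with local--global compatibility at every finite place.
\item[(c)] For such a $\rho$, no nonzero class in $H^1(G_{F,S},\ad\rho)$ lies in $H^1_g$ at all $v\mid p$.
\end{enumerate}
\end{theorem}

Part (a) is the finiteness theorem of \cite{KW}; for arbitrary regular weights see \cite[\S4]{EGPZ}. We need it only on ordinary and twisted Fontaine--Laffaille components. These are potentially diagonalizable, so the argument of \cite[\S4.3]{BLGGT} also applies. Part (b) is \cite{Ki,HT,Tu}, together with \cite{Car,Sk} for the compatibility. Part (c) is \cite{Al}; irreducible subgroups of $\GL_2(\overline\F_p)$ are adequate because $p\ge7$.

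\subsection{Varying the Weight}
For $v\in\Sigma_2$, the Fontaine--Laffaille lifting ring with fixed determinant is formally smooth of relative dimension $4$ \cite[\S2.4.1]{CHT}.

Let $v\in\Sigma_1$, and let $\overline\chi$ be a Jordan--H\"older factor of $\rb|_{G_v}$. Let $\Rt_{v,\overline\chi}$ represent pairs $(\varrho,\chi)$ in which $\varrho$ lifts $\rb|_{G_v}$ with determinant $\delta$, $\chi$ lifts $\overline\chi$, and
\begin{equation}\label{eq:rank}
\text{any two rows of the matrices }\varrho(g)-\chi(g)\ (g\in G_v)\text{ have determinant zero.}
\end{equation}
Over a field, \eqref{eq:rank} says that $G_v$ acts on some line through $\chi$. The same is true over a local ring if one of these rows is nonzero modulo the maximal ideal. The character $\overline\chi^2\overline\delta^{-1}$ is unramified, so it differs from $\overline\varepsilon$. Local duality gives
\begin{equation}\label{eq:H2}
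H^2(G_v,\overline\chi^2\overline\delta^{-1})=0.
\end{equation}
Rings of this kind were studied by Snowden \cite{Sn2}. In our situation their structure is elementary.

\begin{lemma}\label{lem:local}
The ring $\Rt_{v,\overline\chi}$ is Cohen--Macaulay and $\OO$-flat of relative dimension $5$.
\end{lemma}

\begin{proof}
Suppose first that $\rb|_{G_v}$ is not scalar. A point then consists of a line, a character $\chi$, and a cocycle with values in $\chi^2\delta^{-1}$. By \eqref{eq:H2} and the Euler characteristic formula, these choices are unobstructed and have $1$, $2$ and $2$ parameters.

Suppose that $\rb|_{G_v}$ is scalar. After twisting, it is trivial and $\delta=1$. Both $\varrho$ and $\chi$ factor through the maximal pro-$p$ quotient of $G_{\Q_p}$, which is free on two generators $g_1,g_2$. Since $p$ is odd, the eight entries of the matrices $\varrho(g_i)-\chi(g_i)$ are formal coordinates on the space of all pairs. The identity
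\[\varrho(gh)-\chi(gh)=\varrho(g)\bigl(\varrho(h)-\chi(h)\bigr)+\chi(h)\bigl(\varrho(g)-\chi(g)\bigr)\]
shows that their four rows generate all the others. So our ring is defined by the $2\times2$ minors of a generic $4\times2$ matrix, and has the stated properties \cite{HE}.
\end{proof}

We record one more local fact. Let $A$ be a finite $E$-algebra, and let $\varrho$ be an extension of $A(\delta\chi^{-1})$ by $A(\chi)$, where $\chi$ lifts $\overline\chi$ and has finite order on inertia. Then
\begin{equation}\label{eq:cris}
\varrho\text{ is potentially crystalline, with weights }\{0,m-1\}.
\end{equation}
Indeed, $M=A(\chi^2\delta^{-1})$ has $H^0=0$ because its weight is nonzero, and $H^2=0$ by \eqref{eq:H2}. Also $\mathrm{Fil}^0D_{\mathrm{dR}}(M)=0$. Hence $H^1_f(G_v,M)$ and $H^1(G_v,M)$ both have dimension $\dim_EA$.

Let $\Rt$ classify deformations of $\rb$, as in $R_S$, which satisfy the Fontaine--Laffaille conditions at $\Sigma_2$ and come with characters $\chi_v$ satisfying \eqref{eq:rank} at $\Sigma_1$. It is a product of local rings, indexed by the choices of the $\overline\chi_v$. The restrictions of the $\chi_v$ make it an algebra over
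\[\Lambda=\OO\Bigl[\!\Bigl[\prod_{v\in\Sigma_1}(1+p\Z_p)\Bigr]\!\Bigr].\]
Let $\Rt_n$ be the quotient on which every $\chi_v$ is trivial on $1+p^n\Z_p$.

\begin{prop}\label{prop:free}
The ring $\Rt$ is finite and free over $\Lambda$. Each $\Rt_n[1/p]$ is \'etale over $E$, and its points are modular.
\end{prop}

\begin{proof}
For finiteness, it is enough by Nakayama's lemma to show that $\Rt/\mathfrak m_\Lambda$ is Artinian. If it is not, then it has a continuous map to some $\F'[[T]]$ with infinite image. Let $(\rho_T,\chi_v)$ be the resulting point. Each $\chi_v$ is constant on inertia.

For $v\in\Sigma_1$, saturating an invariant line makes $\rho_T|_{G_v}$ upper triangular over $\F'[[T]]$. Lift $\chi_v$ to $\OO'[[T]]$ so that it is the Teichm\"uller lift on inertia. By \eqref{eq:H2}, the extension lifts too. By \eqref{eq:cris}, all $\Qp$-specializations of this lift are ordinary and potentially crystalline, with fixed weights and inertial type. So the lift, and hence $\rho_T|_{G_v}$, factors through the corresponding lifting ring.

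It follows that $\rho_T$ factors through a ring $R'$ as in Theorem \ref{thm:known}, and is constant by part (a). The $\chi_v$ are roots of its characteristic polynomials, so they are constant as well. This is a contradiction.

Put $s=|\Sigma_1|$, and consider a local factor $\Rt'$ of $\Rt$. Let $R^{\mathrm{loc}}$ be the completed tensor product of the corresponding local rings at $p$. By Lemma \ref{lem:local} it is Cohen--Macaulay of dimension $1+4d+s$. Since $\rb$ is totally odd, Kisin's presentation \cite[Proposition 4.1.5]{Ki2} gives, for some $a\ge0$,
\[\Rt'[[y_1,\dots,y_{4d-1}]]\cong R^{\mathrm{loc}}[[x_1,\dots,x_{a+d-1}]]/(f_1,\dots,f_{a+d}).\]
Thus $\dim\Rt'\ge1+s=\dim\Lambda$. Finiteness forces equality. So the $f_i$ form a regular sequence and $\Rt'$ is Cohen--Macaulay. By the Auslander--Buchsbaum formula, it is free over $\Lambda$.

The points of $\Rt_n[1/p]$ are modular by \eqref{eq:cris} and Theorem \ref{thm:known}(b). At such a point the two characters of $G_v$, for $v\in\Sigma_1$, are distinct. A tangent vector therefore preserves a line at $v$, and is potentially crystalline there by \eqref{eq:cris}. It is also potentially crystalline at $\Sigma_2$. By Theorem \ref{thm:known}(c) the deformation of the representation is trivial. The deformation of $\chi_v$ is then trivial too, again because the two characters are distinct. So all tangent spaces vanish.
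\end{proof}

\subsection{Interpolation}
For an endomorphism $\phi$ of a free module of rank two, put $h_n(\phi)=\tr\mathrm{Sym}^n\phi$ for $n\ge0$, and $h_n(\phi)=0$ for $n<0$. Let $\rho$ be the universal deformation over $\Rt$. For $v\in\Sigma_2$, let $\phi_v$ be Frobenius on the Fontaine--Laffaille module of $\rho\otimes\eta_v^{-1}$. For $\xi\in F$ totally positive, define $C_j(\xi)\in\Rt$ as the product over all finite places $w$ of
\begin{equation}\label{eq:C}
\begin{cases}
h_{w(\xi)}(\rho(\Fr_w)) & w\notin S,\\
\mathbf 1_{w(\xi)=0} & w\in S,\ w\nmid p,\\
\eta_w(\xi)\,h_{w(\xi)}(\phi_w) & w\in\Sigma_2,\\
\chi_w(\xi)\,\mathbf 1_{w(\xi)\ge j_w} & w\in\Sigma_1.
\end{cases}
\end{equation}
Let $k'$ be the weight which is $m$ on $\Sigma_1$ and agrees with $k$ on $\Sigma_2$. For a linear functional $\ell$ on a ring and an element $x$ of that ring, write $x\ell$ for the functional $y\mapsto\ell(xy)$.

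\begin{lemma}\label{lem:interp}
Let $N$ be sufficiently divisible. For every $j$ and every continuous $\OO$-linear map $\ell:\Rt\to\OO_\nu$, there are an $n$ and a section $G_{j,\ell}$ of $\omega^{k'}$ on $X_j(n)\otimes\OO_\nu$ with expansion $\sum\ell(C_j(\xi))q^\xi$. For $w\notin S$ and $v\in\Sigma_1$, we have
\begin{align*}
T_wG_{j,\ell}&=G_{j,x\ell}, & x&=q_w\tr\ad\rho(\Fr_w)-1,\\
\langle u\rangle_vG_{j,\ell}&=G_{j,x\ell}, & x&=u^{m-1}\delta(u)\chi_v(u)^{-2},\\
s_vG_{j,\ell}&=G_{j+2,x\ell}, & x&=\delta(p)\chi_v(p)^{-2},
\end{align*}
where $\delta$ is restricted to $G_v$.
\end{lemma}

\begin{proof}
First let $y$ be a $\Qp$-point of some $\Rt_n$, and let $\Pi$ be its automorphic representation. Normalize $\Pi$ so that $\Pi_w\otimes|\det|^{1/2}$ corresponds to the Weil--Deligne representation of $\rho_y|_{G_w}$. Its central character is $\psi|\cdot|^{-m}$. The holomorphic vector whose finite components have Kirillov functions $c_w$ has expansion
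\[\sum_{\xi\gg0}\ \prod_{v\mid p}\xi_v^{(k'_v-m)/2}\prod_wc_w(\xi)\ q^\xi .\]
We choose the $c_w$ so that the coefficients are $y(C_j(\xi))$.

For $w\notin S$, the function in \eqref{eq:C} is the spherical one. For $w\in\Sigma_2$, it is $\xi_w^{(k_w-m)/2}$ times a twist of a spherical function by a smooth character, and that twist is fixed by $\SL_2(\Z_p)$.

For $w\in\Sigma_1$, the representation $\Pi_w$ is a principal series, and $\chi_w$ is one of the two characters of its Weil--Deligne representation. So the function in \eqref{eq:C} lies in the Kirillov model. It is fixed by the upper unipotent elements preserving $L_j$. By smoothness and the Iwahori decomposition, it has the level of $X_j(n)$ for large $n$.

For the remaining $w\in S$, the characteristic function of the units is obtained from the new vector by subtracting a fixed average of unipotent translates. The conductor of $\Pi_w$ is at most $2$ plus the Swan conductor of $\rb|_{G_w}$. Hence one $N$ works for every $y$.

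We obtain holomorphic forms $G_{j,y}$. The formula for $T_w$ is the usual Satake eigenvalue. For $v\in\Sigma_1$, the matrix $\mathrm{diag}(a^{-1},a)$ acts on the Kirillov model by
\[c(x)\longmapsto\psi_v(a)|a|^{-m}c(a^{-2}x).\]
Taking $a=u$ and $a=p$ gives the other two formulas for $G_{j,y}$, since $\psi_v(u)=u^{m-1}\delta(u)$ and $\psi_v(p)=\delta(p)$.

Now a continuous $\ell$ factors through some $\Rt_n$, which is free over $\OO$. Lift it to $\widetilde\ell:\Rt_n\to\OO$. Since $\Rt_n[1/p]$ is \'etale, we can write $\widetilde\ell=\sum_y\beta_yy$ with $\beta_y\in\Qp$. The form $\sum_y\beta_yG_{j,y}$ has coefficients $\widetilde\ell(C_j(\xi))\in\OO$. By the $q$-expansion principle it is integral, after increasing $n$, and we let $G_{j,\ell}$ be its reduction. The three formulas follow by linearity and comparison of expansions.
\end{proof}

\subsection{Proof of Theorem \ref{thm:univ}}
For $v\in\Sigma_1$, let $\phi_v$ be Frobenius on the unramified representation $\rho^{\mathrm{univ}}|_{G_v}\otimes\eta_v^{-1}$ over $R$. Let $a_v$ be its trace. Its determinant is $b_v=\delta(p)\in\OO^\times$. Put
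\[B=R[\alpha_v:v\in\Sigma_1]\big/(\alpha_v^2-a_v\alpha_v+b_v).\]
Let $\chi_v$ be $\eta_v$ times the unramified character with value $\alpha_v$ on Frobenius. The rows of $\phi_v^n-\alpha_v^n$ are combinations of those of $\phi_v-\alpha_v$, which has determinant zero. So \eqref{eq:rank} holds, and we obtain a surjection $\Rt\to B$. On $\Lambda$ it factors through $\OO$. By Proposition \ref{prop:free}, $B$ and its subring $R$ are finite over $\OO$.

The ring $B$ is free over $R$ on the squarefree monomials in the $\alpha_v$. Let $\lambda:B\to R$ extract the coefficient of $\prod\alpha_v$. Then
\[\lambda\Bigl(\prod\alpha_v^{n_v+1}\Bigr)=\prod h_{n_v}(\phi_v)\qquad(n_v\ge0),\]
since both sides satisfy the same recursions and initial conditions. Given an $\OO$-linear map $\ell:R\to\OO_\nu$, define a functional on $\Rt$ by
\[\ell_j(x)=\ell\Bigl(\lambda\Bigl(x\prod\alpha_v^{1-j_v}\Bigr)\Bigr).\]

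In $B$ we have $\chi_v(u)^2=\delta(u)$ for $u\in\Z_p^\times$. By Lemma \ref{lem:interp}, $\langle u\rangle_v$ multiplies $G_{j,\ell_j}$ by $u^{m-1}$. Therefore
\[f_{j,\ell}=G_{j,\ell_j}\prod_{v\in\Sigma_1}\theta_v^{1-m}\]
descends to a section of $\omega^k$ on $X_{j,\nu}^{\mathrm{ord}}$. Its expansion is $\sum\ell(c_j(\xi))q^\xi$. Here $c_j(\xi)\in R$ is the product \eqref{eq:C}, with the factor at each $v\in\Sigma_1$ replaced by
\[\eta_v(\xi)\,h_{v(\xi)-j_v}(\phi_v).\]

Fix $v\in\Sigma_1$. Since $b_v\alpha_v^{-2}\cdot\alpha_v^{1-j_v}=b_v\alpha_v^{1-(j_v+2)}$, Lemma \ref{lem:interp} gives
\[s_vf_{j,\ell}=b_vf_{j+2,\ell}.\]
Combine this with \eqref{eq:Tv} and the identity $h_n+b_vh_{n-2}=a_vh_{n-1}$, valid for $n\ge1$. We obtain
\[T_vf_{j,\ell}=f_{j+1,\,a_v\ell}.\]
Thus the finite modules $M_j=\{f_{j,\ell}:\ell\in\mathrm{Hom}_\OO(R,\OO_\nu)\}$ satisfy the hypotheses of Proposition \ref{prop:stable}. Every $f_{j,\ell}$ is therefore a form on $X_j\otimes\OO_\nu$.

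Write $R$ as a direct sum of cyclic $\OO$-modules, and apply this to the coordinate functionals. For a free summand, let $\nu$ tend to infinity and use \eqref{eq:koecher}. This gives a form $f$ with coefficients in $R$ and expansion $\sum c_0(\xi)q^\xi$. We have $c_0(1)=1$, and the formula for $T_w$ comes from Lemma \ref{lem:interp}. \qed

\section{Rigidity}

\begin{proof}[Proof of the Main Theorem]
Choose $m\in\{2,3\}$ with the parity of the $k_v>1$. By Tate's theorem, $r$ lifts to a representation $\rho$ into $\GL_2(\OO)$ which is unramified almost everywhere; see \cite{Pa}. A character with pro-$p$ image has a square root. After twisting, we may therefore assume that $\det\rho=\psi\varepsilon^{1-m}$ with $\psi$ of finite order.

If $k_v=1$, then $r|_{G_v}$ is unramified, and it has an unramified lift. If $k_v>1$, it has a crystalline lift with weights $\{0,k_v-1\}$. This is because crystalline representations lift through a central torus \cite{Wi}, \cite[\S3.2]{Pa}. In both cases $\rho|_{G_v}$ is the twist of this lift by a character $\eta_v$, and we may arrange that $\eta_v(p)=1$.

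Choose finitely many unramified places whose Frobenius elements generate the Galois group of the field cut out by $\rb$ and $\overline\varepsilon$, and whose images span $\mathrm{End}(\ad\rho)$. Taylor's potential modularity theorem, in the form given by Snowden \cite[\S\S5, 7, 8]{Sn}, provides a totally real extension over which $\rb$ is modular and in which any prescribed finite set of places splits completely. We prescribe the chosen places and those above $p$. All our hypotheses persist over this extension, and restriction is injective on $H^1_f$. So we may assume that $\rb$ is modular.

Let $c$ be a cocycle representing a class in $H^1_f(F,\ad\rho)$, scaled to have values in $M_2(\OO)$. Consider
\[\rho_\epsilon=(1+\epsilon c)\rho:G_{F,S}\longrightarrow\GL_2(\OO[\epsilon]),\qquad\epsilon^2=0.\]
For $v\in\Sigma_1$, the representation $\ad\rho$ is unramified, so $H^1_f$ consists of the unramified classes. Hence $\rho_\epsilon\otimes\eta_v^{-1}$ is unramified. For $v\in\Sigma_2$, it is a lattice in a crystalline representation with weights $0$ and $k_v-1\le p-2$, so it is Fontaine--Laffaille. Thus $\rho_\epsilon$ defines a map $R\to\OO[\epsilon]$.

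The image of the form in Theorem \ref{thm:univ} is $f'+\epsilon f''$, where $f'$ and $f''$ are holomorphic forms of weight $k$ and $f'\ne0$. Write its $T_w$-eigenvalue as $t_w'+\epsilon t_w''$. Then
\[(T_w-t'_w)f'=0,\qquad(T_w-t'_w)f''=t''_wf'.\]
Since $T_w$ is diagonalizable, $t''_w=0$. By the Chebotarev density theorem, $\ad\rho_\epsilon$ has the same trace as $\ad\rho$.

As $\ad\rho$ is absolutely irreducible, Carayol's lemma \cite{Car2} shows that $\ad\rho_\epsilon$ is the trivial deformation over $E[\epsilon]$. So the class of $c$ dies under the adjoint embedding $\ad\rho\to\mathrm{End}(\ad\rho)$. The trace form splits this embedding equivariantly. Hence the class of $c$ is zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:geom}]
In both cases, $\g$ is a form of $\mathfrak{sl}_2$ over a totally real field $K$. Exactly one simple factor of $\g\otimes\C$ has Hodge types $(\pm1,\mp1)$, and the others are of type $(0,0)$ \cite{Mu,Za}. Hodge classes on powers of $X$ are absolutely Hodge \cite{De}. So $G_F$ acts on $\g\otimes\Q_p$, and acts on its centroid through a homomorphism $G_F\to\mathrm{Aut}(K)$ independent of $p$.

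A complex conjugation preserves the distinguished factor for the corresponding real embedding of $F$. It therefore fixes an embedding of $K$, and acts trivially on $K$. Thus the field cut out by this homomorphism is totally real. Let $F_1\ne\Q$ be a totally real number field containing it. Over $F_1$ we have
\[\g\otimes\Qp=\bigoplus_{\sigma:K\to\Qp}\ad r_\sigma .\]

Each complex conjugation acts $K$-linearly on the Betti realization, and nontrivially, since it exchanges the types $(1,-1)$ and $(-1,1)$. As $K$ is a field, it acts nontrivially on every factor. This is hypothesis (1). At primes of good reduction which split completely in $F_1$, hypothesis (3) holds with $k_v\in\{1,2\}$.

The Mumford--Tate conjecture holds for $X$. For K3 surfaces see \cite{An}. For the fourfolds it follows from the theorems of Deligne and Faltings, because no proper connected reductive subgroup of $\SL_2^3$ is irreducible on the triple tensor product. By \cite{CM}, the Galois image has bounded index in the $\Z_p$-points of the Mumford--Tate group. For large $p$, the image of $\overline r_\sigma$ therefore contains $\PSL_2(\F_p)$, which gives hypothesis (2). The Main Theorem applies over $F_1$, and restriction to $F_1$ is injective.
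\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:inf}]
Take $F=\Q(\sqrt2)$ and $p=7$, and consider the curves
\[C_s:\ y^8=x^3+sx+s,\qquad s\in\P^1\smallsetminus\{0,-27/4,\infty\}.\]
The part of $H^1(C_s)$ on which $\mu_8$ acts faithfully is a hermitian plane over $\Q(\zeta_8)$, unimodular at $7$. By the Chevalley--Weil formula, its signature is $(1,1)$ at one real place of $\Q(\sqrt2)$ and definite at the other. Its special unitary Lie algebra is a form of $\mathfrak{sl}_2$ over $\Q(\sqrt2)$. The group $G_F$ acts on $\mu_8$ through $\pm1$, so it acts linearly on the $7$-adic realization of this algebra. Choosing a coefficient prime above $7$ gives a local system $r$ over $F$ with values in $\PGL_2(\Z_7)$. Its specializations are totally odd, by the argument in the preceding proof.

The geometric monodromy is the projective Burau representation of the braid group on three strands at a primitive eighth root of unity; see \cite{Mc}. The local monodromies at $\infty$, $0$ and $-27/4$ have orders $2$, $3$ and $8$, and they keep these orders modulo $7$. No proper subgroup of $\PGL_2(\F_7)$ contains elements of orders $3$ and $8$. So the monodromy modulo $7$ is $\PGL_2(\F_7)$, and by Serre's lifting lemma the monodromy group is $\PGL_2(\Z_7)$.

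Let $\Delta\subset\PGL_2(\F_7)$ be the normalizer of the split torus, which is dihedral of order $12$. Let $Y\to\P^1$ be the associated cover, of degree $28$. The cosets of $\Delta$ correspond to the involutions outside $\PSL_2(\F_7)$. The generator of order $8$ lies outside $\PSL_2(\F_7)$, so the generator of order $2$ does too. Counting commuting involutions gives the cycle types
\[1^42^{12},\qquad 1^13^9,\qquad 4^18^3 .\]
By the Riemann--Hurwitz formula, $Y$ has genus zero. The unique unramified point above $s=0$ is rational, so $Y\cong\P^1_F$.

Near that point, $s$ is a local parameter. For each $v\mid7$, there is thus a nonempty open subset of $Y(F_v)$ on which $v(s)$ is a positive multiple of $3$. There we can write $s=a^3/b^2$, with $v(a)>0$ and $v(b)=0$. Then $C_s$ is a $\mu_8$-twist of $y^8=x^3+ax+b$, which has good reduction. Such a twist does not change $r$. By the signatures above, hypothesis (3) holds, with weight $2$ at one place above $7$ and weight $1$ at the other.

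We now apply Hilbert irreducibility, for $7$-adic groups \cite[\S10.6]{Se} and with weak approximation \cite{Ek}. It gives infinitely many points of $Y(F)$ in these open sets, for which the image of $r$ is the full preimage of $\Delta$, and for which the fields cut out by $\overline r$ are pairwise distinct.

At each such point, lift $r$ to $\rho$ as in the proof of the Main Theorem. Then $\rb$ is odd and dihedral, hence modular. Also $\overline r$ is unramified at the place of weight one, where $F(\zeta_7)$ is totally ramified, so its image on $G_{F(\zeta_7)}$ is still $\Delta$. Theorem \ref{thm:univ} gives a nonzero form of weight $[2,1]$ or $[1,2]$, which is cuspidal because its weight is not parallel. Conjugating $F$ if necessary, we may take the weight to be $[2,1]$.

Every cuspidal representation of $\SL_2$ occurs in the restriction of one of $\GL_2$ \cite{LL}. We obtain a Hilbert eigenform whose adjoint Satake parameters are those of $\ad r$ at almost all places. It does not have CM, because $r$ has open image. Since the fields cut out by $\overline r$ are pairwise distinct, these forms fall into infinitely many twist classes.
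\end{proof}

\begin{thebibliography}{BLGGT}\small
\bibitem[AHTW]{AHTW} L. A'Campo, B. Hevesi, J. Thorne, D. Whitmore, \emph{Adjoint Bloch--Kato Selmer groups of regular algebraic automorphic Galois representations}, arXiv:2607.11769.
\bibitem[Al]{Al} P. Allen, \emph{Deformations of polarized automorphic Galois representations and adjoint Selmer groups}, Duke Math. J. 165 (2016).
\bibitem[An]{An} Y. Andr\'e, \emph{On the Shafarevich and Tate conjectures for hyperk\"ahler varieties}, Math. Ann. 305 (1996).
\bibitem[BLGGT]{BLGGT} T. Barnet-Lamb, T. Gee, D. Geraghty, R. Taylor, \emph{Potential automorphy and change of weight}, Ann. of Math. 179 (2014).
\bibitem[BK]{BK} S. Bloch, K. Kato, \emph{$L$-functions and Tamagawa numbers of motives}, The Grothendieck Festschrift I (1990).
\bibitem[BHPS]{BHPS} T. Bouchet, J. Hanselman, A. Pieper, S. Schiavone, \emph{Mumford-type Shimura curves contained in the Torelli locus}, arXiv:2510.00093.
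\bibitem[BT]{BT} K. Buzzard, R. Taylor, \emph{Companion forms and weight one forms}, Ann. of Math. 149 (1999).
\bibitem[CM]{CM} A. Cadoret, B. Moonen, \emph{Integral and adelic aspects of the Mumford--Tate conjecture}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[Ca]{Ca} F. Calegari, \emph{Non-minimal modularity lifting in weight one}, J. reine angew. Math. 740 (2018).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, \emph{Modularity lifting beyond the Taylor--Wiles method}, Invent. Math. 211 (2018).
\bibitem[CGH]{CGH} F. Calegari, D. Geraghty, M. Harris, \emph{Bloch--Kato conjectures for automorphic motives}, arXiv:1907.08694.
\bibitem[Car1]{Car} H. Carayol, \emph{Sur les repr\'esentations $\ell$-adiques associ\'ees aux formes modulaires de Hilbert}, Ann. Sci. ENS 19 (1986).
\bibitem[Car2]{Car2} H. Carayol, \emph{Formes modulaires et repr\'esentations galoisiennes \`a valeurs dans un anneau local complet}, Contemp. Math. 165 (1994).
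\bibitem[CHT]{CHT} L. Clozel, M. Harris, R. Taylor, \emph{Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations}, Publ. Math. IH\'ES 108 (2008).
\bibitem[De]{De} P. Deligne, J. Milne, A. Ogus, K. Shih, \emph{Hodge cycles, motives, and Shimura varieties}, LNM 900 (1982).
\bibitem[DR]{DR} P. Deligne, K. Ribet, \emph{Values of abelian $L$-functions at negative integers over totally real fields}, Invent. Math. 59 (1980).
\bibitem[Ek]{Ek} T. Ekedahl, \emph{An effective version of Hilbert's irreducibility theorem}, Progr. Math. 91 (1990).
\bibitem[EJ]{EJ} A.-S. Elsenhans, J. Jahnel, \emph{Examples of K3 surfaces with real multiplication}, LMS J. Comput. Math. 17 (2014).
\bibitem[EGPZ]{EGPZ} M. Emerton, T. Gee, L. Pan, X. Zhu, \emph{Prescribed lifts of $2$-dimensional representations}, preprint.
\bibitem[GO]{GO} E. Goren, F. Oort, \emph{Stratifications of Hilbert modular varieties}, J. Algebraic Geom. 9 (2000).
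\bibitem[Hi]{Hi} H. Hida, \emph{$p$-adic automorphic forms on Shimura varieties}, Springer (2004).
\bibitem[HE]{HE} M. Hochster, J. Eagon, \emph{Cohen--Macaulay rings, invariant theory, and the generic perfection of determinantal loci}, Amer. J. Math. 93 (1971).
\bibitem[HT]{HT} Y. Hu, F. Tan, \emph{The Breuil--M\'ezard conjecture for non-scalar split residual representations}, Ann. Sci. ENS 48 (2015).
\bibitem[Ka]{Ka} P. Kassaei, \emph{Modularity lifting in parallel weight one}, J. Amer. Math. Soc. 26 (2013).
\bibitem[KP]{KP} C. Khare, S. Patrikis, \emph{Effective bounds for adjoint Bloch--Kato Selmer groups of Hilbert modular forms}, arXiv:2611.33361.
\bibitem[KW]{KW} C. Khare, J.-P. Wintenberger, \emph{Serre's modularity conjecture (II)}, Invent. Math. 178 (2009).
\bibitem[Ki1]{Ki} M. Kisin, \emph{The Fontaine--Mazur conjecture for $\GL_2$}, J. Amer. Math. Soc. 22 (2009).
\bibitem[Ki2]{Ki2} M. Kisin, \emph{Modularity of $2$-dimensional Galois representations}, Current Developments in Mathematics 2005.
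\bibitem[LL]{LL} J.-P. Labesse, R. Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. 31 (1979).
\bibitem[Mc]{Mc} C. McMullen, \emph{Braid groups and Hodge theory}, Math. Ann. 355 (2013).
\bibitem[MS]{MS} R. Moy, J. Specter, \emph{There exist non-CM Hilbert modular forms of partial weight 1}, arXiv:1407.3872.
\bibitem[Mu]{Mu} D. Mumford, \emph{A note of Shimura's paper ``Discontinuous groups and abelian varieties''}, Math. Ann. 181 (1969).
\bibitem[NT]{NT} J. Newton, J. Thorne, \emph{Adjoint Selmer groups of automorphic Galois representations of unitary type}, J. Eur. Math. Soc. 25 (2023).
\bibitem[Pa]{Pa} S. Patrikis, \emph{Variations on a theorem of Tate}, Mem. Amer. Math. Soc. 258 (2019).
\bibitem[PS]{PS} V. Pilloni, B. Stroh, \emph{Surconvergence, ramification et modularit\'e}, Ast\'erisque 382 (2016).
\bibitem[Ra]{Ra} M. Rapoport, \emph{Compactifications de l'espace de modules de Hilbert--Blumenthal}, Compositio Math. 36 (1978).
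\bibitem[Sc]{Sc} G. Schaeffer, \emph{Hecke stability and weight $1$ modular forms}, Math. Z. 281 (2015).
\bibitem[Se]{Se} J.-P. Serre, \emph{Lectures on the Mordell--Weil theorem}, Vieweg (1989).
\bibitem[Sh]{Sh} G. Shimura, \emph{On the Eisenstein series of Hilbert modular groups}, Rev. Mat. Iberoamericana 1 (1985).
\bibitem[Sk]{Sk} C. Skinner, \emph{A note on the $p$-adic Galois representations attached to Hilbert modular forms}, Doc. Math. 14 (2009).
\bibitem[Sn1]{Sn} A. Snowden, \emph{On two dimensional weight two odd representations of totally real fields}, arXiv:0905.4266.
\bibitem[Sn2]{Sn2} A. Snowden, \emph{Singularities of ordinary deformation rings}, Math. Z. 288 (2018).
\bibitem[Tu]{Tu} S.-N. Tung, \emph{On the automorphy of $2$-dimensional potentially semistable deformations of $G_{\Q_p}$}, Algebra Number Theory 15 (2021).
\bibitem[Wi]{Wi} J.-P. Wintenberger, \emph{Propri\'et\'es du groupe tannakien des structures de Hodge $p$-adiques et torseur entre cohomologies cristalline et \'etale}, Ann. Inst. Fourier 47 (1997).
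\bibitem[Za]{Za} Yu. Zarhin, \emph{Hodge groups of K3 surfaces}, J. reine angew. Math. 341 (1983).
\end{thebibliography}
\end{document}
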